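\documentclass{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}[proposition]{Claim}

\newcommand{\ext}{{\rm Ext}}
\newcommand{\mf}{\mathcal{MF}}
\newcommand{\T}{\mathcal{T}_{g,m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Scc}{\mathcal{S}}
\newcommand{\VP}{\mathcal{P}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A Blaschke--Santal\'o inequality for measured foliations]
{Extremal length from intersection number:\\
a Blaschke--Santal\'o inequality for measured foliations}
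\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The geometric intersection number defines a polarity on the space of measured foliations of a surface of finite type. We prove a sharp upper bound for the product of the Thurston measures of a set and its polar. Equality holds exactly for the extremal length balls of Riemann surfaces. We also show that extremal length functions are the only homogeneous convex solutions of a Monge--Amp\`ere equation defined by the intersection number.

As a consequence, Teichm\"uller space is the set of solutions of a topological problem: its points are the closed sets of measured foliations of largest measure in which all intersection numbers are at most one. Extremal length, the Teichm\"uller distance and the Gardiner--Masur compactification are read off from these sets. We give an application to large systems of simple closed curves with bounded pairwise intersection numbers.
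\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The extremal length of a measured foliation is defined by solving an analytic problem on a Riemann surface. The intersection number of two measured foliations is defined by counting crossings. The purpose of this paper is to recover the first from the second.

\subsection{Motivation}
\paragraph{{\bf Extremal length and intersection number}}
The geometry of extremal length was founded by Kerckhoff \cite{Ker} and by Gardiner and Masur \cite{GM}. With Bonahon's treatment of hyperbolic length \cite{Bon1} as a model, Miyachi asked whether this geometry can be developed in terms of intersection number \cite[Question 1]{Mi}. He extended the intersection number to the cone over the Gardiner--Masur compactification, and found Teichm\"uller space in this cone as a hyperboloid.

The cone itself is defined as a closure of the set of square roots of extremal length functions and their multiples. Thus the conformal structures have to be known in advance, and the following problem remains.

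\begin{question}\label{q:1}
Can extremal length functions be singled out, among all functions on measured foliations, by means of the intersection number alone?
\end{question}

\paragraph{{\bf Relation to convex geometry}}
For the once-punctured torus, the space of measured foliations is $\R^2/\pm1$, the intersection number is $|\det|$, and the extremal length balls are the centered ellipses. Blaschke's inequality characterizes ellipses as the symmetric convex sets which maximize the product of the area and the area of the polar. So Question \ref{q:1} has a classical answer in this case.

For larger surfaces, the space of measured foliations is only piecewise linear and its symmetry group is discrete. There are no reflections with which to symmetrize, and extremal length is a transcendental function. Nevertheless, we will see that the same answer is correct.

\subsection{Results}
Let $\Sigma$ be an oriented surface of genus $g$ with $m$ punctures, and suppose that $n=3g-3+m\ge1$. Let $\T$ be its Teichm\"uller space, $\Scc$ the set of non-trivial non-peripheral simple closed curves, $\mf$ the space of measured foliations, and $I(\cdot,\cdot)$ the geometric intersection number. We denote by $\mu$ the Thurston measure, normalized as the Lebesgue measure of the Dehn--Thurston coordinates. For $X\in\T$, set
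$$
B_X=\{F\in\mf\mid\ext_X(F)\le1\},\qquad \Lambda_n=\frac{(\pi/2)^n}{n!}.
$$

\subsubsection{The inequality}
Our main theorem answers Question \ref{q:1}.

\begin{theorem}[Blaschke--Santal\'o inequality]\label{thm:main}
Let $A,B\subset\mf$ be Borel sets of positive measure such that $I(F,G)\le1$ for all $F\in A$ and $G\in B$. Then
$$
\mu(A)\,\mu(B)\le\Lambda_n^2 .
$$
Equality holds if and only if there are $X\in\T$ and $r>0$ such that $A=rB_X$ and $B=r^{-1}B_X$ up to null sets.
\end{theorem}

We also obtain the functional form. If $f_1,f_2\colon\mf\to(-\infty,\infty]$ are Borel functions with $f_1(F)+f_2(G)\ge I(F,G)$ for all $F,G$, then
\begin{equation}\label{eq:functional}
\int e^{-f_1}d\mu\int e^{-f_2}d\mu\le\pi^{2n}.
\end{equation}
Here $0\cdot\infty=0$. Equality holds for $f_1=f_2=\ext_X/2$.

\subsubsection{Rigidity of the duality map}
A \emph{gauge} is a function on $\mf$ of the form $N(F)=\max_{G\in B}I(F,G)$, with $B\subset \mf$ compact, which is positive on $\mf-\{0\}$. Its \emph{dual} is the gauge
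$$
N^*(G)=\max\{I(F,G)\mid N(F)\le1\}.
$$
We have $I(F,G)\le N(F)N^*(G)$ and $N^{**}=N$. We call $F$ and $G$ \emph{partners} if
$$
N(F)^2=N^*(G)^2=I(F,G).
$$
Every $F$ has a partner, and for almost every $F$ it is unique (Lemma \ref{lem:partner}). This defines the \emph{duality map} $T_N\colon F\mapsto G$. It plays the role of the gradient of $N^2/2$.

\begin{theorem}[Rigidity]\label{thm:rigidity}
The duality map of a gauge $N$ pushes $\mu$ forward to a constant multiple of $\mu$ if and only if $N=r\,\ext_X^{1/2}$ for some $X\in\T$ and $r>0$.
\end{theorem}

No smoothness of $N$ is assumed. The hypothesis is a weak form of the equation $\det D^2(N^2)={\rm const}$. Thus Theorem \ref{thm:rigidity} is a counterpart, for homogeneous functions on $\mf$, of the theorem of J\"orgens, Calabi and Pogorelov.

\subsubsection{An isodiametric model of Teichm\"uller space}
Taking $A=B$, we obtain a construction of Teichm\"uller space which involves neither complex structures nor metrics on $\Sigma$.

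\begin{corollary}[Isodiametric model]\label{cor:model}
Let $A\subset\mf$ be a closed set with $I\le1$ on $A\times A$. Then $\mu(A)\le\Lambda_n$. The map $X\mapsto B_X$ is a bijection from $\T$ onto the family of such sets of measure $\Lambda_n$, and
\begin{equation}\label{eq:model}
\ext_X(F)^{1/2}=\max_{G\in B_X}I(F,G),\qquad
d_T(X,Y)=\log\max_{B_X\times B_Y}I .
\end{equation}
\end{corollary}

The formulas \eqref{eq:model} are classical; the new point is the characterization of the sets $B_X$. It follows that the Gardiner--Masur cone consists of the functions $\max_{G\in A}I(\cdot,G)$, where $A$ is a Hausdorff limit of multiples of extremal sets. By continuity, the intersection number of \cite[Theorem 1]{Mi} between the functions given by $A$ and $A'$ is $\max_{A\times A'}I$.

\subsubsection{Systems of curves}
A \emph{$k$-system} is a finite subset of $\Scc$ whose members pairwise intersect at most $k$ times (cf.\ \cite{JMM}). For instance, $\Gamma_k(X)=\{\gamma\in\Scc\mid\ext_X(\gamma)\le k\}$ is a $k$-system. By Mirzakhani's equidistribution theorem \cite{Mir} and the constancy of $\mu(B_X)$, we have $\#\Gamma_k(X)\sim c_\Sigma k^n$ as $k\to\infty$, where $c_\Sigma>0$ depends only on $\Sigma$.

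\begin{corollary}[Extremal systems of curves]\label{cor:systems}
Fix $\eps>0$. For each large $k$, let $\Gamma_k$ be a $k$-system such that every curve in $\Scc$ intersects some member of $\Gamma_k$ at least $\eps\sqrt k$ times. Then $\#\Gamma_k\le(c_\Sigma+o(1))k^n$. If $\#\Gamma_k\sim c_\Sigma k^n$, there are $X_k\in\T$ such that $\Gamma_k$ and $\Gamma_k(X_k)$ differ by $o(k^n)$ curves.
\end{corollary}

Some non-degeneracy condition is needed. On the once-punctured torus $c_\Sigma=3/\pi$, while the slopes $\infty,0,1,\dots,k$ form a $k$-system.

\subsubsection{Earlier work and the method}
Dumas \cite{Du} showed, for closed surfaces, that the Hubbard--Masur map is symplectic on each stratum. He deduced that the rotations of quadratic differentials preserve $\mu$, and presented Mirzakhani's theorem that $\mu(B_X)$ does not depend on $X$ \cite[Corollary 5.9, Theorem 5.10]{Du}. The first of these consequences contains the ``if'' part of Theorem \ref{thm:rigidity}. Theorem \ref{thm:main} identifies the constant in the second as a maximum.

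Our convex charts on $\mf$ come from Thurston \cite{Th}, Bonahon \cite{Bon2}, and Minsky and Weiss \cite{MW}; see \cite{BBFS} for the convexity of lengths in such charts. In them we adapt Caffarelli's localization argument \cite{Caf}, following the idea of Figalli, Kim and McCann \cite{FKM} of changing the chart with the section. This shows that the graph of the duality map is a smooth family of quadratic differentials outside a singular set. We prove that the singular set has capacity zero. A computation in the manner of Calabi \cite{Cal}, applied to the Thurston symplectic form, and a Hodge-theoretic argument then show that the family is complex analytic. Finally, it lies over a single Riemann surface because $\T$ is a bounded domain.

In the opposite direction, special K\"ahler potentials are known to solve the real Monge--Amp\`ere equation \cite{BC}. See \cite{HJMM} for this equation on other singular affine spaces.

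\subsection{Plan of this paper}
In \S\ref{sec:prelim} we recall the necessary Teichm\"uller theory. In \S\ref{sec:convex} we introduce the convex charts and compute $\mu(B_X)$. Theorem \ref{thm:rigidity} is proved in \S\S\ref{sec:regularity}--\ref{sec:rigidity}. In \S\ref{sec:degeneration} we study the volume product of degenerating gauges, by induction on $n$. In \S\ref{sec:proofs} we prove Theorem \ref{thm:main} and the corollaries.

\section{Teichm\"uller theory}\label{sec:prelim}

\subsection{Measured foliations}\label{subsec:mf}
We refer to \cite{FLP,PH}. A pants decomposition $\{\gamma_j\}_{j=1}^n$ gives Dehn--Thurston coordinates $(a_j,s_j)\in\R^2/\pm1$ on $\mf$. Here $a_j=I(\cdot,\gamma_j)$, and the Dehn twist along $\gamma_j$ adds $a_j$ to $s_j$. We have $d\mu=\prod da_j\,ds_j$. This measure is invariant under the mapping class group and homogeneous of degree $d=2n$.

A pair $(F,G)$ \emph{fills} if $I(F,H)+I(G,H)>0$ for all $H\ne0$. If $I(F,G)>0$ and $(F,G)$ does not fill, then
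\begin{equation}\label{eq:nonfilling}
I(F,\gamma)=I(G,\gamma)=0\quad\text{for some }\gamma\in\Scc .
\end{equation}
Indeed, take a minimal measured lamination $H$ with $I(F,H)=I(G,H)=0$. It does not fill $\Sigma$, since $I(F,G)>0$. We take for $\gamma$ either $H$, if it is a closed curve, or a boundary curve of its supporting subsurface.

\subsection{Extremal length}
Let $Q(X)\cong\C^n$ be the space of integrable holomorphic quadratic differentials on $X$, with the $L^1$-norm. Let $\varpi\colon Q\to\T$ be the bundle of non-zero differentials. Assign to $q$ the foliations $F=|{\rm Re}\sqrt q|$ and $G=|{\rm Im}\sqrt q|$. By \cite{GM}, this is a homeomorphism from $Q$ onto the open set of filling pairs, and we write $q=(F,G)$. Each of $F$ and $G$ gives a homeomorphism $Q(X)\to\mf$ \cite{HM,Ker}, and
$$
\|q\|=I(F,G)=\ext_X(F)=\ext_X(G).
$$
Together with Minsky's inequality $I(F,G)^2\le\ext_X(F)\ext_X(G)$ for arbitrary $F,G$ \cite{Min1}, this shows that $\ext_X^{1/2}$ is a gauge equal to its dual. Kerckhoff's formula $e^{2d_T(X,Y)}=\max\ext_Y/\ext_X$ then gives \eqref{eq:model}.

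\subsection{The case $n=1$}\label{subsec:n=1}
In this case $\mf=\R^2/\pm1$ and $I((a,s),(b,t))=|at-bs|$. Gauges are norms on $\R^2$, and the $\ext_X$ are the positive definite quadratic forms of determinant one. Theorem \ref{thm:main} is the planar Blaschke--Santal\'o inequality with its equality case \cite{Sch}. Theorem \ref{thm:rigidity} follows from J\"orgens' theorem that an entire convex Alexandrov solution of $\det D^2\phi=1$ is quadratic \cite{Fi}. \emph{Until the end of \S\ref{sec:rigidity}, we assume $n\ge2$.}

\subsection{Period coordinates}\label{subsec:period}
Let $Q_0\subset Q$ be the principal stratum: all zeros are simple and all punctures are simple poles. The set $Q(X)\cap Q_0$ is the complement of a proper algebraic subset of $Q(X)$.

For $q\in Q_0$, let $H\cong\R^d$ be the anti-invariant real first cohomology of the double cover on which $\sqrt q$ is a $1$-form. Let $\omega$ be half of the cup product on $H$. The class
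$$
z=[\sqrt q]=x+\ii\,y\in H\otimes\C
$$
is a local holomorphic coordinate on $Q_0$ \cite{Ve}. Two such coordinates differ locally by a real linear symplectic map. We use the following standard facts.

\begin{itemize}
\item[(P1)] Locally, $F$ depends only on $x$ and $G$ only on $y$. Thus $q$ has a neighborhood $U\times V\subset\mf\times\mf$, a \emph{product chart}, such that $x$ is a coordinate on $U$, $y$ is a coordinate on $V$, and $I=\omega(x,y)$ on $U\times V$.
\item[(P2)] In either coordinate, $\mu=|\omega^n|/n!$. Indeed, $\omega$ is the Thurston form, for which $\partial/\partial s_j$ is the Hamiltonian field of $a_j$ up to sign \cite{Pa}. See also \cite{MT} for the normalization.
\item[(P3)] The space $H^{1,0}\subset H\otimes\C$ of classes of holomorphic forms depends holomorphically on $q$. It is $\omega$-isotropic, contains $z$, and contains no non-zero real class. It contains the tangent vectors of the fiber $Q(X)$, which are the classes of the forms $\dot q/(2\sqrt q)$.
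\item[(P4)] A Delaunay triangulation of $q$ is a triangulation by saddle connections. It contains every shortest saddle connection, and its edges have length at most twice the diameter of $q$ (cf.\ \cite{MS}).
\end{itemize}

For an oriented lift $e$ of a saddle connection, the period $x(e)$ is a non-zero linear function of $x\in H$. Consider a triangulation of $q\in Q_0$ by saddle connections with $x(e)\ne0$ for all edges. Let $P\subset H$ be the convex cone on which all $x(e)$ have the same signs as at $q$. For $x\in P$, the numbers $|x(e)|$ are weights on a fixed train track dual to the triangulation, whose complementary regions are trigons and once-punctured monogons. They define $F_x\in\mf$, and the map $x\mapsto F_x$ extends the inverse of the coordinate in (P1).

\begin{lemma}\label{lem:track}
For every $G'\in\mf$, the function $x\mapsto I(F_x,G')$ is convex on $P$.
\end{lemma}

\begin{proof}
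This is the well-known convexity in train track charts. By continuity and homogeneity, it suffices to check subadditivity for integral weights and $G'\in\Scc$. Two carried multicurves can be put in minimal position while remaining carried, since a bigon between them contains no complementary region. Put $G'$ in minimal position with both. The multicurve with the sum of the weights is obtained by resolving their crossings, which creates no new intersection with $G'$.
\end{proof}

\section{Convexity on $\mf$}\label{sec:convex}

\subsection{Half-space charts}
We call $G\in\mf$ \emph{generic} if the following hold.
\begin{itemize}
\item[(G1)] $G$ has no saddle connections, all punctures are $1$-pronged, all other singularities are $3$-pronged, and $I(F,G)=0$ only for multiples $F$ of $G$.
\item[(G2)] There are $q_0=(F_0,G)\in Q_0$ and $t_k\to\infty$ with the following property. Under the flow $(x,y)\mapsto(e^{-t}x,e^ty)$, the orbit of $q_0$ lies at the times $t_k$ in a compact subset of $Q_0$ modulo the mapping class group, and every tangent vector $(v,0)$ at $q_0$ with $\omega(v,y)=0$ is contracted to zero at these times.
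\end{itemize}
Almost every $G$ is generic. This follows from the unique ergodicity of almost all foliations \cite{Ma}, and from the recurrence and the non-uniform hyperbolicity of the Teichm\"uller flow \cite{Ve}. Set $C_G=\{F\mid I(F,G)>0\}$. The next proposition is essentially known \cite{Th,Bon2,MW}. We include a proof of the version we need.

\begin{proposition}[Half-space chart]\label{prop:chart}
Let $G$ be generic. The real part of the period coordinate of $(F,G)$ continues to a homogeneous, measure-preserving homeomorphism from $C_G$ onto the half-space $\{x\in H\mid\omega(x,y)>0\}$. In this chart:
\begin{itemize}
\item[(1)] $I(\cdot,G)$ is linear, and $I(\cdot,G')$ is convex for all $G'\in\mf$;
\item[(2)] for each relatively compact convex open set $U\subset C_G$, there is a neighborhood $V$ of $G$ such that $U\times V$ is a product chart.
\end{itemize}
\end{proposition}

\begin{proof}
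By (G1), $C_G$ is the complement of a closed ray. Hence it is contractible, and $C_G\times\{G\}\subset Q_0$. So $x$ continues to a local homeomorphism from $C_G$ to the half-space. It is homogeneous, and it preserves measure locally by (P2).

Let $x_0$ be the image of $F_0$, and let $\omega(v,y)=0$. By (G2), for large $k$ the flow carries the segment $[x_0,x_0+v]$ into a period chart about the image of $q_0$. Flowing back, we see that the segment lifts to $C_G$. Together with scaling, this gives a continuous section over the whole half-space. The image of a section of a local homeomorphism is open and closed, so it is all of $C_G$.

It also follows that, for each $F\in C_G$, the orbit of $(F,G)$ returns to a compact set at the times $t_k$. The Delaunay edges at these times have bounded lengths, whereas saddle connections with $x(e)=0$ are stretched by $e^{t_k}$. Hence $(F,G)$ has a triangulation with no such edge. By Lemma \ref{lem:track}, $I(\cdot,G')$ is locally convex, which proves (1). For (2), choose a ball $V$ with $U\times V\subset Q_0$, continue the period coordinate over $U\times V$, and use (P1).
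\end{proof}

We regard $C_G$ as a convex cone by means of this chart, and denote its addition by $+_G$. By (1),
\begin{equation}\label{eq:subadd}
I(F_1+_GF_2,G')\le I(F_1,G')+I(F_2,G'),\quad\text{with equality if }G'=G.
\end{equation}
Every gauge is convex on $C_G$. It is also locally convex in every product chart $U\times V$, since $V$ contains a generic point. All these statements are symmetric in the two foliations.

\subsection{Duality}
For a gauge $N$, we always write
$$
\phi=N^2/2,\qquad\psi=(N^*)^2/2,\qquad D(F,G)=\phi(F)+\psi(G)-I(F,G).
$$
Then $D\ge0$, and $D(F,G)=0$ exactly when $F$ and $G$ are partners.

\begin{lemma}\label{lem:partner}
Almost every $F$ has exactly one partner.
\end{lemma}

\begin{proof}
By convexity, almost every $F$ is generic and a point of differentiability of $\phi$. Any partner $G$ of such an $F$ lies in $C_F$. By (2) of Proposition \ref{prop:chart}, we may use the same coordinate $x$ near $F$ for all $G\in C_F$. Since $D(\cdot,G)$ is minimal at $F$, the coordinate $y$ of $G$ in $C_F$ is determined by $d\phi=\omega(\cdot,y)$.
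\end{proof}

\subsection{Extremal length balls}
We recover the results of \cite{Du} quoted in the introduction, allowing punctures and computing the constant.

\begin{proposition}\label{prop:ball}
For $X\in\T$, the duality map of $\ext_X^{1/2}$ preserves $\mu$, and $\mu(B_X)=\Lambda_n$.
\end{proposition}

\begin{proof}
The duality map sends $F$ to $G$ for $(F,G)\in Q(X)$. On $Q(X)\cap Q_0$, let $\omega_x$ and $\omega_y$ be the pull-backs of $\omega$ by $x$ and $y$. They are equal, since $H^{1,0}$ is isotropic. The rest of $Q(X)$ corresponds to non-generic foliations. This proves the first assertion.

The function $u(q)=\|q\|=\frac{\ii}{2}\omega(z,\bar z)$ satisfies
$$
\tfrac{\ii}{2}\partial\bar\partial u=\pm\tfrac12(\omega_x+\omega_y)=\pm\omega_x .
$$
As $u$ is continuous and plurisubharmonic, its Monge--Amp\`ere measure gives no mass to proper algebraic subsets. Hence $\mu(B_X)$ is the mass of $(\frac{\ii}{2}\partial\bar\partial u)^n/n!$ on $\{u<1\}$. This mass is the same for all complex norms $u$ on $\C^n$. Indeed, by homogeneity it is a fixed multiple of the generalized Lelong number with weight $\log u$, and this number does not change when a bounded function is added to the weight \cite[Chapter III, \S\S5 and 7]{De}. For $u=\sum|q_j|$, the substitution $q_j=w_j^2$ gives the value $2^{-n}\pi^n/n!$.
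\end{proof}

\section{Regularity of the duality map}\label{sec:regularity}

Since $T_{rN}=r^2T_N$, Proposition \ref{prop:ball} gives one direction of Theorem \ref{thm:rigidity}. For the other, we may assume after scaling that $T=T_N$ preserves $\mu$. \emph{We keep this assumption through \S\ref{sec:rigidity}.} By Lemma \ref{lem:partner}, the map $T^*=T_{N^*}$ satisfies $T^*\circ T={\rm id}$ almost everywhere, so it also preserves $\mu$.

\subsection{An estimate for sections}
Let $F$ and $G$ be generic, and suppose that $0<h<\psi(G)$ and $D(F,G)\le h/2$. The \emph{section}
$$
S=\{F'\mid D(F',G)\le h\}
$$
is a compact convex subset of $C_G$ with non-empty interior. Put
$$
u(F',G')=I(F',G')-I(F',G)-I(F,G')+I(F,G).
$$
This function is convex in $F'\in C_G$, and convex in $G'\in C_F$. It vanishes if $F'=F$ or $G'=G$, and
\begin{equation}\label{eq:cross}
D(F',G')-D(F,G')=D(F',G)-D(F,G)-u(F',G').
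\end{equation}

\begin{lemma}\label{lem:section}
There is a constant $C$, depending only on $d$, such that for all $G'\in C_F$
$$
\min_Su(\cdot,G')\ge-C\max\Bigl\{h,\ \max_Su(\cdot,G')\Bigr\}.
$$
\end{lemma}

\begin{proof}
Let $P_s=\{G'\in C_F\mid u(\cdot,G')\le s\text{ on }S\}$. For $s>0$, this is a convex set containing $G$. Set $K=2d+2$.

\emph{Step 1.} Let $G'\in P_{h/4}$ be generic. By \eqref{eq:cross}, $D(\cdot,G')>D(F,G')$ on $\partial S$. On the other hand, $D(\cdot,G')\le D(F,G')$ on the segment of $C_{G'}$ from $F$ to a partner of $G'$, by convexity. So this partner lies in $S$, and $\mu(P_{h/4})\le\mu(S)$. The homothety of $C_F$ with center $G$ and ratio $1/(4K)$ maps $P_{Kh}$ into $P_{h/4}$. Hence
$$
\mu(P_{Kh})\le(4K)^d\mu(S).
$$

\emph{Step 2.} By John's theorem, there is an ellipsoid $E$ with $E\subset S\subset dE$, where we dilate about the center of $E$. Let $G'$ be a partner of some $F'\in\frac12E$. By \eqref{eq:cross}, the convex function $v=u(\cdot,G')-u(F',G')$ is at most $h$ on $S$. For $F''\in S$, the point $F'-(F''-F')/(2d+1)$ lies in $E$. Since $v(F')=0$, we get $v(F'')\ge-(2d+1)h$. As $u(F,G')=0$, it follows that $|u(\cdot,G')|\le Kh$ on $S$. Thus the set
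$$
R=\{G'\in P_{Kh}\mid u(\cdot,G')\ge-Kh\text{ on }S\}
$$
has measure at least $\mu(\frac12E)\ge(2d)^{-d}\mu(S)$.

\emph{Step 3.} Suppose that $u(F'',G'')=-Mh$ with $F''\in S$, $G''\in P_{Kh}$ and $M>K$. Apply to $P_{Kh}$ the homothety with center $G''$ and ratio $\theta<(M-K)/(M+K)$. By convexity, $u(F'',\cdot)<-Kh$ on the image. So the image is a subset of $P_{Kh}$ disjoint from $R$, and
$$
\mu(R)\le\frac{2dK}{M+K}\,\mu(P_{Kh}).
$$
Steps 1 and 2 now bound $M$ in terms of $d$. This proves the lemma for $G'\in P_{Kh}$.

If $s=\max_Su(\cdot,G')>Kh$, let $G''$ be the image of $G'$ under the homothety with center $G$ and ratio $Kh/s$. Then $u(\cdot,G'')\le(Kh/s)\,u(\cdot,G')$, so the case $G''\in P_{Kh}$ gives the result.
\end{proof}

\subsection{The graph of the duality map}
Let $L$ be the set of pairs $(F,G)$ of non-zero partners, and let $L_0=L\cap Q_0$.

\begin{proposition}[Regularity]\label{prop:regular}
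The set $L$ is the graph of a homeomorphism $T$ of $\mf-\{0\}$. In a product chart about a point of $L_0$, the functions $\phi$ and $\psi$ are smooth near that point, $L$ is given by $d\phi=\omega(\cdot,y)$, and
$$
\det D^2\phi=\det D^2\psi=1
$$
in a symplectic basis of $H$.
\end{proposition}

\begin{proof}
Let $G_0\ne0$, and let $\Phi$ be the compact set of its partners. The function $I(\cdot,G_0)$ is constant on $\Phi$. Take $\beta\in\Scc$, and let $F_0$ maximize $I(\cdot,\beta)$ on $\Phi$. Choose generic $F_k\to F_0$ and $G_k\to G_0$. Then choose positive $h_k\to0$ such that $D(\cdot,G_k)\le h_k/2$ on $\Phi\cup\{F_k\}$.

The corresponding sections $S_k$ contain $\Phi$ and converge to it. On $\Phi$, the functions $u_k(\cdot,\beta)$ converge to $I(\cdot,\beta)-I(F_0,\beta)\le0$. Hence $\max_{S_k}u_k(\cdot,\beta)\to0$, and Lemma \ref{lem:section} shows that $I(\cdot,\beta)$ is constant on $\Phi$. As $\beta$ is arbitrary, $\Phi$ is a point. By symmetry, $L$ is the graph of a bijection. It is a homeomorphism, because $L\cup\{0\}$ is closed and both projections are proper.

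In a product chart, $\omega(\cdot,y(TF))$ is a subgradient of the convex function $\phi$ at $F$. It depends on $F$ continuously and injectively, and preserves Lebesgue measure. So $\phi$ is a strictly convex Alexandrov solution of $\det D^2\phi=1$. Such solutions are smooth (see \cite{Fi}). The same holds for $\psi$, which is locally the Legendre transform of $\phi$.
\end{proof}

We transfer $\mu$ to $L$ by either projection. By (G1), $L_0$ has full measure. We give $L_0$ the Riemannian metric $\sg=D^2\phi$, which is also equal to $D^2\psi$ in the coordinate $y$. Its volume is $\mu$. Since the cofactor matrix of a Hessian is divergence-free, its Laplacian is $\Delta=\sum\sg^{kl}\partial_k\partial_l$ in the coordinate $x$. Norms of covectors are taken with respect to $\sg$.

\section{The singular set has capacity zero}\label{sec:capacity}

Fix $r>1$, and consider the compact set
$$
L(r)=\{(F,G)\in L\mid r^{-1}\le N(F)\le r\}.
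$$
A point of $L-L_0$ is either a non-filling pair or a differential outside the principal stratum. We treat the two cases in turn. In this section $0<\eps<1$, and constants do not depend on $\eps$.

\subsection{Non-filling pairs}
Fix $\gamma\in\Scc$, and set $a=I(F,\gamma)$ and $b=I(G,\gamma)$. These functions are continuous on $L$. By convexity, they are locally Lipschitz on $L_0$.

\begin{lemma}\label{lem:curve}
The function $\varrho_\gamma=\max\{a,b\}$ satisfies
$$
\int_{L(r)\cap\{\varrho_\gamma\le\eps\}}|d\varrho_\gamma|^2d\mu\le C\eps^2 .
$$
\end{lemma}

\begin{proof}
By symmetry, it suffices to estimate the integral of $|db|^2$. Choose a smooth convex function $\theta$ on $[0,\infty)$ with $0<\theta'\le2\eps$, and with $\theta''=1$ on $[0,\eps]$. For $(F,G)\in L$ with $G$ generic, define
$$
R(G)=F+_G\theta'(b(G))\,\gamma .
$$
By \eqref{eq:subadd}, for all $G'$ we have
\begin{multline*}
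I(R(G),G')-\psi(G')-\theta(b(G'))\\
\le\bigl[I(F,G')-\psi(G')\bigr]+\bigl[\theta'(b(G))\,b(G')-\theta(b(G'))\bigr],
\end{multline*}
with equality at $G'=G$. Both brackets are maximal at $G'=G$, and the first is maximal only there. So $G$ is the unique maximum point of the left-hand side. Hence $R$ is injective.

Apply (2) of Proposition \ref{prop:chart} to a set $U$ containing $F$, $\gamma$ and $R(G)$. We see that $b$ is linear near $G$. Moreover, on the generic points near $G$, the map $R$ agrees with the gradient of $\psi+\theta\circ b$ with respect to the pairing $\omega$. Its Jacobian is
$$
\det\bigl(D^2\psi+\theta''(b)\,db\otimes db\bigr)=1+\theta''(b)\,|db|^2 .
$$

Let $V(\eps,r)=\mu\{F\mid I(F,\gamma)\le\eps,\ N(F)\le r\}$. By \eqref{eq:subadd} again,
$$
I(R(G),\gamma)\le I(F,\gamma),\qquad N(R(G))\le N(F)+2\eps N(\gamma).
$$
With $\kappa=1+2\eps N(\gamma)$, the change of variables formula gives
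$$
V(\eps,r)+\int_{L(r)\cap\{\varrho_\gamma\le\eps\}}|db|^2d\mu
\le V(\eps,\kappa r)=\kappa^dV(\eps/\kappa,r)\le\kappa^dV(\eps,r).
$$
Now $\kappa^d-1=O(\eps)$. Also $V(\eps,r)=O(\eps)$, as one sees in Dehn--Thurston coordinates for a pants decomposition containing $\gamma$.
\end{proof}

\subsection{Collision of singularities}
For $q\in Q_0$, let $\ell(q)$ be the length of a shortest saddle connection. This function is locally Lipschitz. It tends to zero as $q$ tends to a point of $Q-Q_0$.

\begin{lemma}\label{lem:collision}
For each compact set $K\subset Q$,
$$
\int_{L_0\cap K\cap\{\ell\le\eps\}}|d\ell|^2d\mu\le C\eps^2 .
$$
\end{lemma}

\begin{proof}
Up to isotopy of $\Sigma$, only finitely many triangulations occur as Delaunay triangulations of points of $K\cap Q_0$. Indeed, there are finitely many up to homeomorphism. For each representative $\tau$, fix a finite filling set of curves, written as edge paths. If $f(\tau)$ occurs, then by (P4) the images of these curves under $f$ have bounded length for some $q\in K$. This leaves finitely many mapping classes $f$.

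Almost every point of $L_0$ has no edge with $x(e)=0$ or $y(e)=0$. Almost everywhere, $|d\ell|^2\le|dx(e)|^2+|dy(e)|^2$ for a shortest edge $e$. By symmetry and finiteness, it is enough to estimate the integral of $|dy(e)|^2$ over the points with a given triangulation, double cover, signs of the real periods of the edges, and shortest edge $e$. These points inject into a bounded part of the cone $P$ of Lemma \ref{lem:track}, and $\phi(F_x)$ is convex on $P$.

Let $v\in H$ be the vector with $x(e)=\omega(v,x)$. At the points in question,
$$
y(e)=\omega(v,y)=\partial_v\phi,\qquad|dy(e)|^2=\partial_v^2\phi .
$$
On each line parallel to $v$, convexity shows that the integral of $\partial_v^2\phi$ over $\{|\partial_v\phi|\le\eps\}$ is at most $2\eps$. Since $\omega(v,v)=0$, the function $x(e)$ is constant on these lines. Hence the lines which meet our bounded set and have $|x(e)|\le\eps$ form a set of transverse measure $O(\eps)$. Fubini's theorem completes the proof.
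\end{proof}

\subsection{Cut-off functions}

\begin{proposition}[Capacity zero]\label{prop:cutoff}
There are locally Lipschitz functions $\chi_k\colon L_0\to[0,1]$ such that ${\rm supp}(\chi_k)\cap L(r)$ is a compact subset of $L_0$, and
$$
\int_{L(r)}|d\chi_k|^2d\mu\to0,\qquad\mu\bigl(L(r)\cap\{\chi_k\ne1\}\bigr)\to0 .
$$
\end{proposition}

\begin{proof}
Suppose that $\varrho>0$ almost everywhere and $\int_{\{\varrho\le\eps\}}|d\varrho|^2d\mu\le C\eps^2$. The function
$$
\min\{1,\ \max\{0,\ 2+k^{-1}\log\varrho\}\}
$$
vanishes for $\varrho\le e^{-2k}$ and equals one for $\varrho\ge e^{-k}$. Summing over the sets $e^{-j-1}<\varrho\le e^{-j}$, we see that its energy is $O(1/k)$.

Let $\delta>0$, and enumerate $\Scc=\{\gamma_j\}$. By Lemma \ref{lem:curve}, there is such a function $\xi_j$ for $\varrho_{\gamma_j}$ with $\|d\xi_j\|_{L^2}+\mu\{\xi_j\ne1\}\le2^{-j}\delta$ on $L(r)$. By \eqref{eq:nonfilling}, the interiors of the sets $\{\xi_j=0\}$ cover the compact set of non-filling pairs in $L(r)$. So a finite product $\xi$ of the $\xi_j$ vanishes near this set, and $\|d\xi\|_{L^2}+\mu\{\xi\ne1\}\le\delta$ on $L(r)$.

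The support $K$ of $\xi$ in $L(r)$ is a compact subset of $Q$. We multiply $\xi$ by the above function for $\varrho=\ell$ with $k$ large, use Lemma \ref{lem:collision}, and let $\delta\to0$.
\end{proof}

\begin{lemma}[Liouville property]\label{lem:liouville}
Let $w$ be a smooth function on a component of $L_0$, invariant under scaling, with $\Delta w\ge\kappa|dw|^2$ for some $\kappa>0$. Then $w$ is constant.
\end{lemma}

\begin{proof}
Let $\eta\ge0$ be a smooth function of $\phi$ supported in $L(r)$. By homogeneity, the $\sg$-gradient of $\phi$ is the radial vector field. So $d\eta$ and $dw$ are orthogonal. We multiply the inequality by $\eta\chi_k^2$, integrate by parts over the component, and use the Cauchy--Schwarz inequality. This gives
$$
\int\eta\chi_k^2|dw|^2d\mu\le4\kappa^{-2}\int\eta|d\chi_k|^2d\mu\to0 .
$$
Since $r$ and $\eta$ are arbitrary, $dw=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:rigidity}}\label{sec:rigidity}

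\subsection{The Thurston form is parallel}
On $L_0$, write $dy=\sA\,dx$. Then $\sg(v,w)=\omega(v,\sA w)$, and $y=\sA x$ by homogeneity. The endomorphism $\sA$ is invertible and skew-adjoint for $\sg$. As a matrix, $\sA=\Omega\sg$ with $\Omega$ constant and skew-symmetric.

\begin{proposition}\label{prop:parallel}
The matrix $\sA^2$ is locally constant in the coordinate $x$.
\end{proposition}

\begin{proof}
Let $\Theta=-\tr\sA^2=\tr(\Omega\sg\Omega^t\sg)>0$. This function is well defined on $L_0$ and invariant under scaling. At a given point, choose linear coordinates in which $\sg$ is the identity matrix, and put $\sC_k=\partial_k\sg$. The array $\sC_{kij}=\partial_k\partial_i\partial_j\phi$ is symmetric. Differentiating $\det\sg={\rm const}$ once and twice, we get $\tr\sC_k=0$ and $\Delta\sg=\sum_k\sC_k^2$. In terms of the skew-symmetric matrices $\sB_k=\Omega\sC_k+\sC_k\Omega$,
\begin{align*}
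\partial_k\Theta&=2\tr(\Omega\sC_k\Omega^t)=\tr(\sB_k\Omega^t),\\
\Delta\Theta&=2\sum_k\bigl(\tr(\Omega\sC_k^2\Omega^t)+\tr(\Omega\sC_k\Omega^t\sC_k)\bigr)=\sum_k|\sB_k|^2 .
\end{align*}

We now argue as in the refined Kato inequality for harmonic forms. We have $\sB_{kij}=\sum_l(\Omega_{il}\sC_{lkj}-\Omega_{jl}\sC_{lki})$. Since $\sC$ is symmetric and trace-free,
$$
\sum_k\sB_{kkj}=0,\qquad\sB_{kij}+\sB_{ijk}+\sB_{jki}=0 .
$$
The first identity expresses $\sB_{11j}$, and the second expresses $\sB_{1ij}$ for $i,j\ne1$, through the $\sB_k$ with $k\ne1$. Hence $\sum_{k\ne1}|\sB_k|^2\ge\kappa|\sB_1|^2$, where $\kappa>0$ depends only on $d$. Rotate the coordinates so that $\partial_k\Theta=0$ for $k\ne1$. Then $|d\Theta|^2\le\Theta|\sB_1|^2$, so $\Theta\Delta\Theta\ge(1+\kappa)|d\Theta|^2$. That is,
$$
\Delta\log\Theta\ge\kappa\,|d\log\Theta|^2 .
$$
By Lemma \ref{lem:liouville}, $\Theta$ is locally constant. Therefore $\sB_k=0$, and $\partial_k(\sA^2)=\Omega\sB_k=0$.
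\end{proof}

\subsection{The graph is complex analytic}
Fix a component $L'$ of $L_0$. The eigenvalues of $\sA^2$ are negative and constant on $L'$. Let $-\lambda^2$ be one of them, with $\lambda>0$. We replace $N$ by $\lambda^{-1/2}N$. This replaces each $(F,G)\in L$ by $(F,G/\lambda)$, and divides $\sA$ and $\sg$ by $\lambda$. We keep the measure $\mu$ of the first factor. Proposition \ref{prop:cutoff} and Lemma \ref{lem:liouville} remain valid, and now $-1$ is an eigenvalue.

Let $E=\ker(\sA^2+1)$, and let $E'$ be the sum of the other eigenspaces. The splitting $H=E\oplus E'$ is locally constant, invariant under $\sA$, and orthogonal for both $\sg$ and $\omega$. We denote components by subscripts.

\begin{claim}\label{claim:irreducible}
$E'=0$.
\end{claim}

\begin{proof}
Suppose that $E'\ne0$. The functions
$$
\rho=\omega(x_E,y_E)=\sg(x_E,x_E),\qquad\rho'=\omega(x_{E'},y_{E'})=\sg(x_{E'},x_{E'})
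$$
are positive on a dense open subset of $L'$, and $\rho+\rho'=N^2$.

\emph{Step 1: $z_E\in H^{1,0}$ on $L'$.} Consider the commuting vector fields
$$
V\colon\ \dot z=z_E,\qquad W\colon\ \dot z=\ii\,z_E .
$$
They are tangent to $L'$, because $y_E=\sA x_E$ and $\sA^2=-1$ on $E$. Both have length $\rho^{1/2}$. Their divergences with respect to $\mu$ are $\dim E$ and $-\tr(\sA|_E)=0$. With $t=\frac12\log\rho$, we have $Vt=1$ and $Wt=V\rho'=W\rho'=0$. Hence, for any non-negative $\eta\in C_c^\infty(0,\infty)$, both fields are divergence-free for the measure
$$
\nu=\eta(\rho')\,\rho^{-(\dim E)/2}\,\mu\quad\text{on }L'\cap\{\rho>0\}.
$$
For $\zeta\in C_c^\infty(\R)$, the support of $\zeta(t)\eta(\rho')$ lies in some $L(r)$. Letting $k\to\infty$ in $\int V(\chi_k\zeta(t))\,d\nu=0$, we get $\int\zeta'(t)\,d\nu=0$. So $t$ pushes $\nu$ forward to a finite multiple of Lebesgue measure.

Let $f$ be the pull-back by $\varpi$ of a bounded holomorphic function on $\T$. Then $Wf=\ii\,Vf$, and hence $(V^2+W^2)|f|^2=4|Vf|^2$. We multiply by $\chi_k^2\zeta(t)^2$, integrate by parts, use the Cauchy--Schwarz inequality and let $k\to\infty$. We obtain
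$$
\int\zeta(t)^2|Vf|^2d\nu\le C\int_\R\zeta'(t)^2dt,
$$
with $C$ independent of $\zeta$. The right-hand side can be made arbitrarily small while $\zeta=1$ on a given interval. Thus $Vf=0$. By the Bers embedding, $\T$ is a bounded domain in $\C^n$. So $V$ is tangent to the fibers of $\varpi$, and (P3) gives $z_E\in H^{1,0}$.

\emph{Step 2.} Choose a point $(F,G)\in L'$ with $G$ generic and $\rho,\rho'>0$, and let $z$ be its period coordinate. Since $\sA$ preserves $E'$, varying $x$ in the direction of $E'$ gives a submanifold of $L'$ contained in $z+E'\otimes\C$. Its tangent space $\{v+\ii\,\sA v\mid v\in E'\}$ contains no complex line, because $\sA^2+1$ is invertible on $E'$. So it is a totally real submanifold of maximal dimension in $z+E'\otimes\C$.

By Step 1, the fixed class $z_E$ belongs to $H^{1,0}$ along this submanifold. This is a holomorphic condition by (P3). Therefore it holds in a full neighborhood of $z$ in $z+E'\otimes\C$.

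Consider the segment $z-sx_{E'}$ for $0\le s\le1$. Since
$$
\omega(x-sx_{E'},y)=\rho+(1-s)\rho'>0,
$$
Proposition \ref{prop:chart} realizes it as a path in $Q_0$. By analytic continuation, $z_E\in H^{1,0}$ along the whole path. At $s=1$, the period $z_E+\ii\,y_{E'}$ also belongs to $H^{1,0}$. Hence so does the real class $y_{E'}$, which must vanish. This contradicts $\rho'>0$.
\end{proof}

\subsection{End of the proof}
By Claim \ref{claim:irreducible}, $\sA^2=-1$. So $L'$ is a complex submanifold of $Q_0$ of dimension $n$. The metric $\sg$ is Hermitian, and its fundamental form is, up to sign, the constant form $\omega$ in the coordinate $x$. Thus $\sg$ is K\"ahler.

Let $f$ be the real part of a bounded holomorphic function on $\T$, pulled back to $L'$. It is bounded, harmonic and invariant under scaling. Since $\Delta f^2=2|df|^2$, Lemma \ref{lem:liouville} applies to $f^2$, and $f$ is constant. Hence $L'\subset Q(X)$ for some $X\in\T$.

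The set $L'$ is open and closed in $Q(X)\cap Q_0$, which is connected and dense in $Q(X)$. Therefore every non-zero $(F,G)\in Q(X)$ belongs to $L$, and
$$
N(F)^2=I(F,G)=\ext_X(F).
$$
Since every $F\ne0$ occurs in this way, Theorem \ref{thm:rigidity} is proved.\qed

\section{The volume product}\label{sec:degeneration}

\subsection{The functional form}
Let $n\ge1$. We define the \emph{volume product} of a gauge by
$$
\VP(N)=\int e^{-\phi}d\mu\int e^{-\psi}d\mu=(2^nn!)^2\,\mu\{N\le1\}\,\mu\{N^*\le1\}.
$$
It is invariant under scaling and under the mapping class group, and $\VP(\ext_X^{1/2})=\pi^{2n}$. Put $M(\Sigma)=\sup_N\VP(N)\in[\pi^{2n},\infty]$.

Suppose that $A$ and $B$ have positive measure and $I\le c$ on $A\times B$. Each of them contains a filling pair, so both are bounded and $c>0$. The gauge $N$ defined by $\overline B$ satisfies
\begin{equation}\label{eq:sets}
A\subset\{N\le c\},\quad B\subset\{N^*\le1\},\quad
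\mu(A)\mu(B)\le\frac{\VP(N)\,c^{2n}}{(2^nn!)^2}.
\end{equation}
We pass from sets to functions by the standard argument of Ball (cf.\ \cite{AKM}).

\begin{lemma}\label{lem:functional}
The inequality \eqref{eq:functional} holds with $M(\Sigma)$ in place of $\pi^{2n}$.
\end{lemma}

\begin{proof}
Let $m_j(s)=e^{-s}\mu\{f_j\le s\}$, so that $\int_\R m_j=\int e^{-f_j}d\mu$. Let $m_0(s)=e^{-s}\max\{s,0\}^n/n!$. By \eqref{eq:sets},
$$
m_1(s)\,m_2(t)\le M(\Sigma)\,m_0\Bigl(\frac{s+t}2\Bigr)^2 .
$$
Since $\int_\R m_0=1$, the Pr\'ekopa--Leindler inequality \cite{Sch} gives the result.
\end{proof}

\subsection{Cutting along a curve}
Let $n\ge2$. \emph{In this subsection we assume \eqref{eq:functional} for all surfaces with smaller $n$.}

Fix $\gamma\in\Scc$ and a pants decomposition containing it. Let $Y$ be $\Sigma$ cut along $\gamma$. For $a\ge0$, let $\M_a$ be the space of measured laminations on $Y$ with mass $a$ on each of the two boundary components. Endpoints of arcs may slide along the boundary, and boundary-parallel components are not allowed. The Dehn--Thurston coordinates of the other pants curves parametrize $\M_a$ and define a measure $\mu_a$. A foliation with $a=I(F,\gamma)>0$ is written
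$$
F=(a,s,F'),\qquad F'\in\M_a,\qquad d\mu=da\,ds\,d\mu_a .
$$
We call a point \emph{rational} if its coordinates are. Rational points of $\M_a$ are weighted systems of arcs and curves, and we denote their geometric intersection number by $I_Y$. For $G'\in\M_0$ we have $I_Y(F',G')=I(F,G')$, which extends continuously to all $F'$ and $G'$.

The space $\M_0$ is the product of the spaces of measured foliations of the components of $Y$; a pair of pants contributes a point of mass one. By applying the hypothesis to one component after the other, we see that \eqref{eq:functional} holds on $\M_0$ with the constant $\pi^{2n-2}$.

\begin{lemma}\label{lem:twist}
There is $C>0$ such that, for rational $F=(a,s,F')$ and $G=(b,t,G')$,
$$
I(F,G)\ge I_Y(F',G')+|at-bs|-Cab .
$$
\end{lemma}

\begin{proof}
Realize $F$ and $G$ by geodesics of a fixed hyperbolic metric, and take the standard collar of $\gamma$. Each strand of $F$ crossing the collar winds $s/a+O(1)$ times (cf.\ \cite[\S3]{Min2}). Indeed, this is true for the Dehn--Thurston representative. On each side, its strands continue along one of finitely many model arcs to the next pants curve, and the lifts of these pants curves confine the endpoints of the geodesic in the annular cover.

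A strand of $F$ and a strand of $G$ therefore meet at least $|s/a-t/b|-C$ times in the collar. Outside the collar, the geodesics represent $F'$ and $G'$. Summing with weights gives the inequality.
\end{proof}

We next compare the slices $\M_b$. Regard the boundary components of $Y$ as holes, and choose an ideal triangulation. We recall the shear coordinates from \cite[\S\S3.1 and 6]{FG}. They identify with a vector space the measured laminations equipped with a spiraling direction at each hole of positive mass. Integral laminations form a lattice. The mass at each hole, with a sign given by the direction, is a linear function. The intersection number with a closed curve is the tropicalization of a positive Laurent polynomial, and hence a maximum of linear functions.

Let $\mathcal V$ be the subspace on which the signed masses vanish at the punctures of $\Sigma$ and agree at the two boundary components. Forgetting the directions maps each of the slices of signed mass $\pm b$ onto $\M_b$. We call a function on $\bigcup_{b\ge0}\M_b$ \emph{convex} if its pull-back to $\mathcal V$ is convex. Thus $I_Y(\cdot,G')$ is convex for every $G'\in\M_0$.

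\begin{lemma}\label{lem:slices}
If $\Psi$ is convex with values in $(-\infty,\infty]$, then
$$
\int e^{-\Psi}d\mu_b\le\int e^{-\Psi}d\mu_0\qquad(b>0).
$$
\end{lemma}

\begin{proof}
On each half of $\mathcal V$, the change to Dehn--Thurston coordinates is a piecewise linear homeomorphism. It preserves the mass and matches the lattices of integral laminations. So it has the same Jacobian on all linear pieces, and Lebesgue measure on the slices $\pm b$ corresponds to $c\mu_b$, with $c$ independent of $b\ge0$. The slice $0$ is the midpoint of the slices $b$ and $-b$, on which the integrals of $e^{-\Psi}$ agree. The Pr\'ekopa--Leindler inequality gives the result.
\end{proof}

\begin{lemma}\label{lem:boundary}
Let $a,b>0$ be rational. Let $f_1$ and $f_2$ be continuous functions on $\M_a$ and $\M_b$ such that $f_1(F')+f_2(G')\ge I_Y(F',G')+ab$ at rational points. Then
$$
\int e^{-f_1}d\mu_a\int e^{-f_2}d\mu_b\le\pi^{2n-2}.
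$$
\end{lemma}

\begin{proof}
Let $\alpha$ be an essential simple arc in $Y$. A regular neighborhood of the union of $\alpha$ and the boundary components it meets is a pair of pants. Its frontier is one curve $c$ or two curves $c_1,c_2$. Accordingly, set
$$
J_\alpha=\tfrac12I_Y(c,\cdot)\qquad\text{or}\qquad J_\alpha=\max\{I_Y(c_1,\cdot),I_Y(c_2,\cdot)\},
$$
where a peripheral curve contributes zero. This function is convex. Drawing the frontier along $\alpha$ and the boundary, we get $J_\alpha\le I_Y(\alpha,\cdot)+b$ on $\M_b$. Counting arcs in the pair of pants, we get $J_\alpha=I_Y(\alpha,\cdot)$ on $\M_0$.

For a closed curve put $J_c=I_Y(c,\cdot)$, and define $J_{F'}$ by linearity for rational $F'\in\M_a$. The arcs of $F'$ have total weight $a$. Hence $J_{F'}\le I_Y(F',\cdot)+ab$ on $\M_b$, and $J_{F'}=I_Y(F',\cdot)$ on $\M_0$. Define convex functions
$$
\Psi=\sup_{F'\in\M_a\ {\rm rational}}\bigl(J_{F'}-f_1(F')\bigr),\qquad
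\Phi=\sup_{G'\in\M_0}\bigl(I_Y(\cdot,G')-\Psi(G')\bigr).
$$
As $f_1$ is bounded below, $\Psi(0)<\infty$ and $\Phi>-\infty$. We have $\Psi\le f_2$ on $\M_b$ and $\Phi\le f_1$ on $\M_a$, first at rational points and then everywhere by lower semicontinuity. Also $\Phi(F')+\Psi(G')\ge I_Y(F',G')$ on $\M_0\times\M_0$. By Lemma \ref{lem:slices} and the hypothesis, the product in the statement is at most $\int e^{-\Phi}d\mu_0\int e^{-\Psi}d\mu_0\le\pi^{2n-2}$.
\end{proof}

\begin{proposition}[Thin gauges]\label{prop:thin}
There is $C=C(\Sigma)$ such that, if $N(\gamma)N^*(\gamma)\le\eps$ for some $\gamma\in\Scc$, then $\VP(N)\le(1+C\eps)^{2n}\pi^{2n}$.
\end{proposition}

\begin{proof}
There are finitely many curves up to the mapping class group, so we may fix $\gamma$. For $F=(a,s,F')$ and $G=(b,t,G')$,
$$
ab\le N(F)N^*(\gamma)\,N(\gamma)N^*(G)\le\eps\,(\phi(F)+\psi(G)).
$$
Let $\kappa=1+(C+1)\eps$, with $C$ as in Lemma \ref{lem:twist}. At rational points,
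$$
\kappa\phi(F)+\kappa\psi(G)\ge I_Y(F',G')+ab+|at-bs| .
$$
By Lemma \ref{lem:boundary},
$$
\int e^{-\kappa\phi(a,s,\cdot)}d\mu_a\int e^{-\kappa\psi(b,t,\cdot)}d\mu_b\le\pi^{2n-2}e^{-|at-bs|}
$$
for rational $a,b>0$ and $s,t$. By Fatou's lemma, this holds for real parameters too. The case $n=1$ of \eqref{eq:functional} now gives $\int e^{-\kappa\phi}d\mu\int e^{-\kappa\psi}d\mu\le\pi^{2n}$. The left-hand side is $\kappa^{-2n}\VP(N)$.
\end{proof}

\subsection{Compactness}
Let $n\ge2$, and fix a basepoint $X_0\in\T$. The following is a version of Mumford's compactness theorem for gauges.

\begin{proposition}[Thick gauges]\label{prop:thick}
For $\eps>0$, there is $C=C(\Sigma,\eps)$ with the following property. If $N(\gamma)N^*(\gamma)\ge\eps$ for all $\gamma\in\Scc$, then after scaling $N$ and applying a mapping class,
$$
C^{-1}\ext_{X_0}^{1/2}\le N\le C\,\ext_{X_0}^{1/2}.
$$
\end{proposition}

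\begin{proof}
Scale $N$ so that the maximum of $I$ on $\{N\le1\}^2$ is one. Then $N^*\le N$. We repeatedly use the fact that $I(\gamma,\cdot)\le\sum c_jI(F_j,\cdot)$, with $c_j\ge0$, implies $N(\gamma)\le\sum c_jN(F_j)$.

\emph{Step 1: some curve has bounded gauge.} Take a filling pair $q=(F_1,F_2)$ with $N(F_j)\le1$ and $\|q\|\ge1/2$. By \cite[Lemma 5.1]{MM}, the flat surface $q$ contains an essential non-peripheral annulus whose boundaries are at distance at least $w=w(\Sigma)>0$. The $q$-length of a curve $\beta$ is at most $I(F_1,\beta)+I(F_2,\beta)$. It is at least $wI(\gamma_1,\beta)$, where $\gamma_1$ is the core of the annulus. So $N(\gamma_1)\le2/w$.

\emph{Step 2: every $\gamma\in\Scc$ is crossed by some $\gamma'\in\Scc$ with $N(\gamma')\le CN(\gamma)$.} Take a weighted simple closed curve $F$ with $N(F)\le1$ and $a=I(F,\gamma)\ge N^*(\gamma)/2$. Realize $F$ and $\gamma$ by geodesics, and choose $p\in\gamma-F$. The arcs of $F-\gamma$ fall into a bounded number of classes under isotopy with endpoints in $\gamma-\{p\}$. The arcs with both ends on the left of $\gamma$ have the same total weight as those with both ends on the right. Hence, for some $c=c(\Sigma)>0$, one of the following exists:
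\begin{itemize}
\item a class of weight at least $ca$ joining the two sides of $\gamma$;
\item two classes of weight at least $ca$, one returning to each side of $\gamma$.
\end{itemize}
Take one arc in each of these classes, and close up along $\gamma-\{p\}$. We get $\gamma'\in\Scc$ with $I(\gamma,\gamma')\in\{1,2\}$, whose homotopy class does not depend on the chosen arcs. Given a simple closed geodesic $\beta$, choose the arcs which meet $\beta$ least. Then
$$
I(\gamma',\beta)\le\frac{2}{ca}I(F,\beta)+2I(\gamma,\beta).
$$
Since $1/a\le2N(\gamma)/\eps$, we get $N(\gamma')\le(4/(c\eps)+2)N(\gamma)$.

\emph{Step 3.} Start with $\Gamma=\{\gamma_1\}$. If the connected system $\Gamma$ does not fill $\Sigma$, the subsurface it fills has a boundary curve $\gamma\in\Scc$, and $I(\gamma,\cdot)\le2\sum_{\alpha\in\Gamma}I(\alpha,\cdot)$. Add to $\Gamma$ the curve $\gamma'$ of Step 2. The new system is connected, and fills a subsurface of smaller Euler characteristic. After a bounded number of steps, we have a filling system $\Gamma$ of curves with bounded gauge.

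Since $I(\alpha,\beta)\le N(\alpha)N(\beta)$, the intersection numbers in $\Gamma$ are bounded. After applying a mapping class, $\Gamma$ belongs to a finite list. Therefore
$$
N^*\ge\max_{\alpha\in\Gamma}\frac{I(\alpha,\cdot)}{N(\alpha)}\ge C^{-1}\ext_{X_0}^{1/2}.
$$
Dualizing gives the upper bound for $N$, and $N\ge N^*$ gives the lower bound.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and the corollaries}\label{sec:proofs}

\subsection{Maximizers}

\begin{lemma}\label{lem:maximizer}
If $\VP(N)=M(\Sigma)$, then $N=r\,\ext_X^{1/2}$ for some $X\in\T$ and $r>0$.
\end{lemma}

\begin{proof}
Let $u$ be a continuous function on $\mf$ with compact support. Set
$$
\phi_t=\phi+tu,\qquad\psi_t(G)=\max_F\bigl(I(F,G)-\phi_t(F)\bigr).
$$
Then $|\psi_t-\psi|\le|t|\sup|u|$. If $G$ has a unique partner $T^*G$, the derivative of $\psi_t(G)$ at $t=0$ is $-u(T^*G)$. By Lemma \ref{lem:functional}, $\int e^{-\phi_t}d\mu\int e^{-\psi_t}d\mu$ is maximal at $t=0$. Differentiating and using $\psi=\phi\circ T^*$, we get
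$$
\int(ue^{-\phi})\circ T^*\,d\mu=c\int ue^{-\phi}\,d\mu,\qquad
c=\frac{\int e^{-\psi}d\mu}{\int e^{-\phi}d\mu}.
$$
Thus $T^*=T_{N^*}$ pushes $\mu$ forward to $c\mu$. Theorem \ref{thm:rigidity} applies to $N^*$, and we dualize.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We show by induction on $n$ that $M(\Sigma)=\pi^{2n}$. By Lemma \ref{lem:functional}, this also gives \eqref{eq:functional}. The case $n=1$ is in \S\ref{subsec:n=1}.

Let $n\ge2$, and suppose that $M(\Sigma)>\pi^{2n}$. Take gauges with $\VP(N_k)\to M(\Sigma)$. By Proposition \ref{prop:thin}, there is $\eps>0$ such that Proposition \ref{prop:thick} applies to $N_k$ for all large $k$. So we may assume that the $N_k$ and $N_k^*$ are uniformly comparable to $\ext_{X_0}^{1/2}$. Along a subsequence, the sets $\{N_k^*\le1\}$ have a Hausdorff limit, which defines a gauge $N$. Then $N_k/N\to1$ uniformly, and hence $N_k^*/N^*\to1$ uniformly. So $\VP(N)=M(\Sigma)$. By Lemma \ref{lem:maximizer}, $\VP(N)=\pi^{2n}$, which is a contradiction.

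The inequality of Theorem \ref{thm:main} now follows from \eqref{eq:sets} with $c=1$. If equality holds, the gauge in \eqref{eq:sets} is a maximizer, and both inclusions are equalities up to null sets. Lemma \ref{lem:maximizer} then identifies $A$ and $B$. The converse follows from $\mu(B_X)=\Lambda_n$.\qed

\subsection{Proof of Corollary \ref{cor:model}}
The bound is Theorem \ref{thm:main} with $B=A$. In the case of equality, $A=B_X$ up to a null set. Since $A$ is closed, $A\supset B_X$. Since $I\le1$ on $A\times B_X$, the first formula of \eqref{eq:model} gives $A\subset B_X$. The second formula shows that $B_X$ determines $X$.\qed

\subsection{Proof of Corollary \ref{cor:systems}}
By \cite{Mir}, the measures $k^{-n}\sum_{\gamma\in\Scc}\delta_{\gamma/\sqrt k}$ converge weakly to $c\mu$ for some $c>0$. Thus $c_\Sigma=c\Lambda_n$.

Let $A_k=\Gamma_k/\sqrt k\subset\mf$. We first show that, after applying mapping classes, the $A_k$ lie in a fixed compact set. The system $\Gamma_k$ fills, so $A_k$ defines a gauge $N_k^*$. Let $N_k$ be its dual. Then $A_k\subset\{N_k\le1\}$. Since $\Gamma_k$ is a $k$-system, also $A_k\subset\{N_k^*\le1\}$, and hence $N_k\ge N_k^*$. By assumption, $N_k(\gamma)N_k^*(\gamma)\ge\eps^2$ for all $\gamma\in\Scc$.

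By Proposition \ref{prop:thick}, we may assume that $t_kN_k$ is comparable to $\ext_{X_0}^{1/2}$ for some $t_k>0$. (For $n=1$, use John's theorem and Mumford compactness.) Then $N_k^*/t_k$ is also comparable to $\ext_{X_0}^{1/2}$, and $N_k\ge N_k^*$ shows that $t_k$ is bounded. So the sets $\{N_k\le1\}$ are uniformly bounded.

Consider any subsequence along which $A_k$ has a Hausdorff limit $A$. Then $I\le1$ on $A\times A$. Along this subsequence, Corollary \ref{cor:model} gives
$$
\limsup k^{-n}\#\Gamma_k\le c\,\mu(A)\le c_\Sigma .
$$
If $\#\Gamma_k\sim c_\Sigma k^n$, then $A=B_X$ for some $X$. In that case, all members of $\Gamma_k$ have extremal length at most $(1+o(1))k$ on $X$. Comparing cardinalities, we see that $\Gamma_k$ and $\Gamma_k(X)$ differ by $o(k^n)$ curves. Since every subsequence has such a further subsequence, the corollary follows.\qed

\end{document}
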